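\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,mathtools,esint}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\dE}{\delta\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Stationary points of anisotropic nonlocal energies]{Reverse H\"older inequality and compactness for\\ stationary points of anisotropic nonlocal energies}
\author{Claude}
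\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that bounded-energy solutions of anisotropic nonlocal Allen--Cahn and Ginzburg--Landau systems of order $2s<1$ subconverge strongly to stationary nonlocal minimal surfaces or stationary fractional harmonic maps. Neither minimality nor stability is assumed, and the kernel may be $\|h\|^{-n-2s}$ for an arbitrary norm. No monotonicity formula is available for such kernels. We replace it by a reverse H\"older inequality for the energy density, which follows from inner variations alone. It also yields compactness and partial regularity for the limiting objects.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
This paper concerns the limit $\eps\to0$ of arbitrary bounded solutions $u:\R^n\to\R^d$ of
\begin{equation}\label{eq}
Lu+\eps^{-2s}\nabla W(u)=0\quad\text{in }\Omega,
\end{equation}
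where $n\ge2$, $s\in(0,\frac12)$, $\Omega\subset\R^n$ is open, and
\[
Lu(x)=\int_{\R^n}(u(x)-u(y))K(x-y)\,dy .
\]
The kernel $K$ is positive, even, homogeneous of degree $-n-2s$, and Lipschitz on the unit sphere. The model case is
\begin{equation}\label{norm}
K(h)=\|h\|^{-n-2s},\qquad \|\cdot\|\text{ an arbitrary norm on }\R^n.
\end{equation}
The potential $W\in C^2(\R^d)$ is nonnegative. Its zero set is a nonempty compact smooth submanifold $\cN$ without boundary, and $D^2W$ is positive definite on the normal spaces of $\cN$. If $\cN$ is a finite set, \eqref{eq} is an Allen--Cahn system. If $\cN$ has positive dimension, it is a Ginzburg--Landau system.

The basic question is whether energy can be lost in the limit. For the fractional Laplacian and a double-well potential it cannot, and the proof rests on a monotonicity formula. To our knowledge the question has been open for anisotropic kernels. We settle it for all kernels \eqref{norm}, and for a larger class described below.

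\subsection{Some known results}
Minimizing nonlocal minimal surfaces were introduced by Caffarelli, Roquejoffre and Savin \cite{CRS}, and Savin and Valdinoci \cite{SV} obtained them as limits of minimizers of the scalar Allen--Cahn energy. The fractional perimeters with kernels \eqref{norm} are due to Ludwig \cite{Lud}.

The closest earlier work is that of Millot, Sire and Wang \cite{MSW}. For $L=(-\Delta)^s$ and a scalar double-well potential, they prove that critical points with bounded energy converge strongly to stationary nonlocal minimal surfaces. They exclude energy concentration by combining the monotonicity formula for the Caffarelli--Silvestre extension with Marstrand's theorem. The regularity theory for the limits \cite{WWW,WW} and the compactness and partial regularity of stationary $s$-harmonic maps into spheres \cite{MPS} also rely on monotonicity.

For general kernels, $BV$ and energy estimates are known under a stability assumption, by Cinti, Serra and Valdinoci \cite{CSV} and by Cabr\'e, Cinti and Serra \cite{CCS}. The density estimate in \cite[Section 2.3]{CCS} is restricted to the fractional Laplacian, because the monotonicity formula is not available for other kernels. Kwa\'snicki and Thompson \cite{KT} recently proved volume density estimates for general kernels, for viscosity subsolutions whose boundary is assumed to be a null set. These results do not give compactness in the energy space for arbitrary critical points.

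Kuusi, Mingione and Sire \cite{KMS} proved self-improving estimates for nonlocal equations by testing with the solution, that is, by outer variations. In a different direction, divergence-free matrix fields cannot concentrate if they stay in a suitable cone. We refer to Serre \cite{Ser} for positive symmetric tensors and to De Philippis and Rindler \cite{DR} for singular parts of measures. Gennaioli and Rindler \cite{GR} obtained higher integrability in any pointed convex cone of invertible matrices, using the heat flow. See \cite{FT,DGPR} for applications to the anisotropic Michael--Simon inequality.

\subsection{Main results}
For measurable $u:\R^n\to\R^d$ and $F:\Omega\to[0,\infty)$, define the energy density $e$ by
\[
\Gamma(u)(x)=\int_{\R^n}|u(x)-u(y)|^2K(x-y)\,dy,\qquad e=\tfrac14\Gamma(u)+F .
\]
For a vector field $X$ and an even kernel $k$, put
\[
\cD_Xk(x,y)=\big(\dv X(x)+\dv X(y)\big)k(x-y)+\big(X(x)-X(y)\big)\cdot\nabla k(x-y).
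\]
When $u$ and $F$ are transported by the flow of $X$, the derivative of the energy is
\[
\dE(u,F)[X]=\frac14\iint|u(x)-u(y)|^2\,\cD_XK(x,y)\,dx\,dy+\int F\dv X\,dx .
\]
Since $|\cD_XK|\le C\|DX\|_\infty K$, we have
\begin{equation}\label{trivial}
|\dE(u,F)[X]|\le C\|DX\|_\infty\int_{\supp X}e\,dx .
\end{equation}

\begin{defn}
The pair $(u,F)$ is \emph{stationary} in $\Omega$ if $e\in L^1_\loc(\Omega)$ and $\dE(u,F)[X]=0$ for all $X\in C_c^\infty(\Omega;\R^n)$.
\end{defn}

Our condition on the kernel involves the bounded, even, matrix-valued function
\[
J(h)=2I+\frac{\nabla K(h)\otimes h}{K(h)} .
\]
We assume throughout that there is $\kappa>0$ with the following property: for every unit vector $\theta$ there is a unit vector $w$ such that
\begin{equation}\tag{K}\label{K}
w\cdot\theta\ge\kappa\quad\text{and}\quad\int_{\R^n}\big(1-\cos(\xi\cdot h)\big)\big(w\cdot J(h)\theta-\kappa\big)K(h)\,dh\ge0\quad\text{for all }\xi\in\R^n.
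\end{equation}

\begin{prop}\label{kernels}
Condition \eqref{K} holds in each of the following cases.
\begin{enumerate}
\item[(a)] $K$ is given by \eqref{norm}, and $s\in(0,\frac12)$ is arbitrary.
\item[(b)] $K(h)=a(h/|h|)|h|^{-n-2s}$, where $a$ is any positive even Lipschitz function on the sphere and $s\le s_0(n,a)$.
\end{enumerate}
\end{prop}

The first theorem uses no equation other than stationarity.

\begin{thm}\label{main}
There are $q\in(1,2)$ and $C$, depending only on $n,s,K$, such that every stationary pair in $\Omega$ satisfies
\begin{equation}\label{RH}
\left(\fint_{B_r(x_0)}e^q\,dx\right)^{1/q}\le C\fint_{B_{2r}(x_0)}e\,dx\qquad\text{whenever }B_{2r}(x_0)\Subset\Omega .
\end{equation}
\end{thm}

We now turn to \eqref{eq} and its limit problem. Fix $\Lambda$ with $\cN\subset\{|b|\le\Lambda\}$, and write
\[
\langle Lu,\varphi\rangle=\frac12\iint(u(x)-u(y))\cdot(\varphi(x)-\varphi(y))K(x-y)\,dx\,dy .
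\]

\begin{defn}
For $\eps\ge0$, the class $\cS_\eps(\Omega)$ consists of the maps with $|u|\le\Lambda$ in $\R^n$ and $\Gamma(u)\in L^1_\loc(\Omega)$ which satisfy the following.
\begin{itemize}
\item If $\eps>0$, then $u$ solves \eqref{eq} weakly. In this case we set $F=\eps^{-2s}W(u)$.
\item If $\eps=0$, then $u$ is a \emph{stationary harmonic map} into $\cN$. This means that $u\in\cN$ a.e.\ in $\Omega$, that $(u,0)$ is stationary in $\Omega$, and that $\langle Lu,\varphi\rangle=0$ for every $\varphi\in H^s\cap L^\infty$ with compact support in $\Omega$ and $\varphi(x)\in T_{u(x)}\cN$ a.e. In this case we set $F=0$.
\end{itemize}
The scaled energy of $u\in\cS_\eps(\Omega)$, and the singular set of $u\in\cS_0(\Omega)$, are
\[
\Theta(x,r)=r^{2s-n}\int_{B_r(x)}e\,dy,\qquad \Sigma(u)=\Big\{x\in\Omega:\liminf_{r\to0}\Theta(x,r)>0\Big\}.
\]
\end{defn}

\begin{thm}\label{reg}
There are $\eta_0,\gamma,C>0$, depending only on $n,s,K,W,\Lambda$, with the following property. If $u\in\cS_\eps(B_r(x_0))$, $0\le\eps\le r$ and $\Theta(x_0,r)\le\eta_0$, then
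\[
r^\gamma[u]_{C^\gamma(B_{r/2}(x_0))}\le C\quad\text{and}\quad \dist(u,\cN)\le C(\eps/r)^\gamma\ \text{ in }B_{r/2}(x_0).
\]
If $u\in\cS_0(\Omega)$, then $\Sigma(u)$ is relatively closed and $u\in C^\gamma_\loc(\Omega\setminus\Sigma(u))$. The upper Minkowski dimension of every compact subset of $\Sigma(u)$ is at most $n-2sq$.
\end{thm}

\begin{thm}\label{conv}
Let $u_k\in\cS_{\eps_k}(\Omega)$, where $\eps_k\ge0$ and $\eps_k\to0$. Suppose that the energy densities $e_k$ are bounded in $L^1_\loc(\Omega)$ and that $u_k$ converges a.e.\ in $\R^n\setminus\Omega$. Then a subsequence converges a.e.\ in $\R^n$ to a map $u\in\cS_0(\Omega)$, and along it the following hold.
\begin{enumerate}
\item[(i)] $u_k\to u$ strongly in $H^{s'}_\loc(\Omega)$ for every $s'<s(2-\frac1q)$, in particular for some $s'>s$.
\item[(ii)] $e_k\to\frac14\Gamma(u)$ in $L^1_\loc(\Omega)$, and $\int_{\Omega'}F_k\,dx=O\big(\eps_k^{2s(q-1)}\big)$ for every $\Omega'\Subset\Omega$.
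\item[(iii)] $u_k\to u$ locally uniformly in $\Omega\setminus\Sigma(u)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{phase}
In Theorem \ref{conv}, let $\cN$ be finite and $\eps_k>0$. Then $\Sigma(u)$ is the set of points of $\Omega$ near which $u$ is not a.e.\ constant. For each small $\delta>0$, the transition sets $Z_k=\{x\in\Omega:\dist(u_k(x),\cN)\ge\delta\}$ converge to $\Sigma(u)$ locally in the Hausdorff sense.
\end{cor}

\begin{rmk}
Let $\cN=\{\pm1\}$. Then $\chi_E-\chi_{\R^n\setminus E}$ belongs to $\cS_0(\Omega)$ exactly when $E$ has locally finite $K$-perimeter and is stationary for it in $\Omega$. Thus Theorem \ref{conv} and Corollary \ref{phase} give the anisotropic version of the convergence theorem of \cite{MSW}. The case $\eps_k=0$ gives compactness of stationary sets with bounded $K$-perimeter. Theorem \ref{reg} shows that their boundaries are null sets.
\end{rmk}

\begin{rmk}
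The restriction $s<\frac12$ in Theorem \ref{main} is sharp. For $s\in[\frac12,1)$ and $L=(-\Delta)^s$, the one-dimensional layer solution satisfies $e\le C(1+|x_n|)^{-2s}$, by the decay estimates of \cite{CS}. As $r\to\infty$, the right-hand side of \eqref{RH} is then $O(r^{-1}\log r)$, while the left-hand side is at least $cr^{-1/q}$.
\end{rmk}

\begin{rmk}
We make no claim about kernels that violate \eqref{K}. Also, for finite $\cN$ our dimension bound $n-2sq$ is weaker than the bound $n-1$ known for the Euclidean fractional perimeter \cite{MSW}.
\end{rmk}

\subsection{Working methods and novelties}
Stationarity says that a nonlocal stress tensor is divergence free. If $m$ is the symbol of $L$, this tensor has, up to transposition, the symbol $m(\xi)I-\xi\otimes\nabla m(\xi)$. Condition \eqref{K} makes all averages of these matrices invertible. In this respect it is a relative of the atomic condition of De Philippis, De Rosa and Ghiraldin \cite{DDG}. For the kernels \eqref{norm} we verify it with Berck's convexity theorem \cite{Ber} and the inequality $2s<1$.

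The idea of smoothing a divergence-free field by the heat flow, in order to exclude concentration, is due to Gennaioli and Rindler \cite{GR}. Their theorem does not apply here, since \eqref{K} holds in frequency space and gives no pointwise constraint on the stress. We therefore localize the stress by Gaussian windows, as in the wave packet proof of the sharp G\aa rding inequality \cite{CF}. This produces a family $T_t$ of invertible matrices. It is neither divergence free nor caloric, and the errors are as large as the energy at the scale $\sqrt t$.

The main point is that this same energy is a \emph{positive} source in the heat equation for the localized energy $\mu_t$. As a result, $(M\mu_t-|T_t|^2/\mu_t)^q$ is almost supercaloric when $M$ is large and $q$ is close to $1$. This gives \eqref{RH}. The exponent $q>1$ then makes the nonlinear part of $Lu$ a superlinear error in a comparison argument, and the other results follow.

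\subsection{Plan of the paper}
Section 2 collects linear estimates. The localized energy and stress are studied in Section 3, and Theorem \ref{main} is proved in Section 4. Section 5 contains the comparison estimates, from which the remaining results are deduced in Section 6. Proposition \ref{kernels} is proved in the appendix.

\section{Preliminaries and Notations}
In Sections 3 and 4, the constants $c,C>0$ depend only on $n,s,K$. In statements about $\cS_\eps$ they may also depend on $W$ and $\Lambda$. We write $(u)_B$ for the mean of $u$ over $B$, and $q'=q/(q-1)$. We put
\[
m(\xi)=\int(1-\cos(\xi\cdot h))K(h)\,dh\approx|\xi|^{2s},\qquad \|u\|_*^2=\int\frac{|u(y)|^2}{(1+|y|)^{n+2s}}\,dy .
\]
For $x\in B_4$ we have $K(x-y)\ge c(1+|y|)^{-n-2s}$. Hence Jensen's inequality gives
\begin{equation}\label{poinc}
\|u-(u)_{B_4}\|_*^2\le C\int_{B_4}\Gamma(u)\,dx .
\end{equation}
Since $2s<1$, the integral defining $Lu(x)$ converges absolutely when $u$ is bounded and Lipschitz near $x$. For a cutoff function $\zeta$,
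\begin{equation}\label{product}
L(\zeta u)(x)=\zeta(x)Lu(x)+\int(\zeta(x)-\zeta(y))u(y)K(x-y)\,dy .
\end{equation}
On compact subsets of the interior of $\{\zeta=1\}$, the last term is Lipschitz with norm at most $C_\zeta\|u\|_*$.

We use three known facts.
\begin{enumerate}
\item[(L1)] \cite[Theorem 1.1]{DKP}. If $u\in H^s(\R^n)$ and $Lu=0$ in $B_r$, then
\[
\sup_{B_{r/2}}|u|\le C\Big(\fint_{B_r}|u|^2\Big)^{1/2}+Cr^{2s}\int_{|y|>r/2}\frac{|u(y)|}{|y|^{n+2s}}\,dy .
\]
\item[(L2)] \cite[Theorem 1.1]{RS}. If $u$ is bounded and $Lu=f$ in $B_1$, then
\[
\|u\|_{C^{2s}(B_{1/2})}\le C\big(\|u\|_{L^\infty(\R^n)}+\|f\|_{L^\infty(B_1)}\big).
\]
If in addition $u\in C^\alpha(\R^n)$, $f\in C^\alpha(B_1)$ and $\alpha+2s\notin\mathbb N$, then $u\in C^{\alpha+2s}(B_{1/2})$.
\item[(L3)] \cite{CK}. The heat kernel of $L$ is a probability density bounded by $Ct|x|^{-n-2s}$. Consequently, the kernel $\mathcal G_\lambda$ of $(L+\lambda)^{-1}$ satisfies
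\[
0\le\mathcal G_\lambda(x)\le C\lambda^{-2}|x|^{-n-2s},\qquad \int\mathcal G_\lambda\,dx=\lambda^{-1}.
\]
\end{enumerate}

\begin{lem}\label{linear}
Let $u$ be bounded, with $\Gamma(u)\in L^1_\loc(B_1)$ and $Lu=f\in L^\infty(B_1)$. Then
\[
\|u\|_{C^{2s}(B_{1/2})}^2+\sup_{B_{1/4}}\Gamma(u)\le C\big(\|f\|_{L^\infty(B_1)}^2+\|u\|_*^2\big).
\]
\end{lem}
\begin{proof}
Put $A=\|f\|_\infty+\|u\|_*$, and take $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ on $B_{9/10}$. By \eqref{product}, $|L(\zeta u)|\le CA$ in $B_{4/5}$. The solution of the Dirichlet problem in $B_{4/5}$ with this right-hand side and zero exterior data is bounded by $CA$, by the maximum principle. Subtracting it and applying (L1) on small balls gives $|u|\le CA$ in $B_{3/4}$.

We cut off once more inside $B_{3/4}$ and apply (L2) on small balls. This gives the H\"older bound. The bound for $\Gamma(u)(x)$ follows by splitting the integral at $|x-y|=\frac14$.
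\end{proof}

\begin{lem}\label{stat}
Let $\eps>0$ and $u\in\cS_\eps(\Omega)$. Then $u\in C^1(\Omega)$ and $(u,F)$ is stationary. If $B_{\eps/2}(x)\subset\Omega$, then $e\le C\eps^{-2s}$ in $B_{\eps/8}(x)$.
\end{lem}
\begin{proof}
The last claim is Lemma \ref{linear} after scaling. That lemma also gives $u\in C^{2s}_\loc(\Omega)$. If $u\in C^\alpha_\loc$ with $\alpha<1$, then $\nabla W(u)\in C^\alpha_\loc$. By \eqref{product} and (L2), $u\in C^{\alpha+2s}_\loc$, where we lower $\alpha$ slightly if $\alpha+2s=1$. After finitely many steps, $u\in C^1(\Omega)$.

Let $\psi\in C_c^\infty(B_2)$ be radial with $\psi=1$ on $B_1$, and put $k_r=(1-\psi(\cdot/r))K$. By symmetry and an integration by parts in $x$,
\[
\frac14\iint|u(x)-u(y)|^2\cD_Xk_r\,dx\,dy=-\iint(u(x)-u(y))\cdot\big(Du(x)X(x)\big)k_r(x-y)\,dx\,dy .
\]
We have $|\cD_Xk_r|\le C\|DX\|_\infty K$, so we may let $r\to0$. This gives
\[
\dE(u,F)[X]=-\int\big(Lu+\eps^{-2s}\nabla W(u)\big)\cdot (Du\,X)\,dx=0 .\qedhere
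\]
\end{proof}

\section{Gaussian averages of the energy and of the stress}
In this section and the next, $(u,F)$ is stationary in $B_4$, with
\begin{equation}\label{normal}
\int_{B_4}e\,dx\le1,\qquad (u)_{B_4}=0 .
\end{equation}
We extend $F$ by zero outside $B_4$. We put $v=\zeta_0u$, where $\zeta_0\in C_c^\infty(B_4)$ and $\zeta_0=1$ on $B_3$. By \eqref{poinc},
\begin{equation}\label{vbound}
\|u\|_*^2+\int_{\R^n}\big(|v|^2+\Gamma(v)+F\big)\,dx\le C,\qquad \Gamma(u)\le2\Gamma(v)+C\ \text{ in }B_1 .
\end{equation}

For a pair of points $(x,y)$, write $\bar x=\frac{x+y}2$ and $h=x-y$. Define
\[
d\nu=\tfrac14|v(x)-v(y)|^2K(h)\,dx\,dy,\quad G_t(x)=(4\pi t)^{-\frac n2}\exp\Big(-\frac{|x|^2}{4t}\Big),\quad a_t(h)=\exp\Big(-\frac{|h|^2}{16t}\Big).
\]
The measure $\nu$ is finite. Hence the following functions are smooth in $(z,t)\in\R^n\times(0,\infty)$:
\begin{align*}
\mu_t(z)&=1+G_t*F(z)+\int G_t(\bar x-z)\,a_t(h)\,d\nu,\\
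T^0_t(z)&=\big(1+G_t*F(z)\big)I+\int G_t(\bar x-z)\,a_t(h)J(h)\,d\nu,\\
\sigma_t(z)&=\int G_t(\bar x-z)\,a_t(h)\frac{|h|^2}{16t}\,d\nu,\\
\beta_t(z)&=\int G_t(\bar x-z)\,a_t(h)\frac{|h|^2}{t+|h|^2}\,d\nu .
\end{align*}
Directly from the definitions,
\begin{equation}\label{basic}
t(\partial_t-\Delta)\mu_t=\sigma_t,\qquad \beta_t\le\min\{\mu_t,16\sigma_t\},\qquad \mu_t\le2^{kn}\mu_{4^kt}\quad(k\ge0).
\end{equation}
Given $(z,t)$, we abbreviate
\[
r=\sqrt t,\qquad \phi=G_t(\cdot-z)^{1/2},\qquad \bar v=(v)_{B_r(z)},\qquad \omega(x)=1+\frac{|x-z|}r .
\]
The weight $a_t$ is chosen so that
\begin{equation}\label{window}
\phi(x)\phi(y)=G_t(\bar x-z)\,a_t(h).
\end{equation}
Finally, we measure oscillations by
\[
Y_\rho(x)=\rho^{-2s}\fint_{B_\rho(x)}|v-(v)_{B_\rho(x)}|^2\,dy .
\]

\begin{lem}
For all $(z,t)$ and $N\ge0$,
\begin{gather}
r^{n/2}\int\frac{\phi(x)|v(x)-\bar v|^2}{(r+|x-z|)^{n+2s}}\,dx\le C\beta_t(z),\label{osc1}\\
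\int\omega^N\phi^2|v-\bar v|^2\,dx\le C_Nr^{2s}\beta_t(z),\label{osc2}\\
Y_r(x)\le C\sigma_t(z)\quad\text{if }|x-z|\le r.\label{osc3}
\end{gather}
\end{lem}
\begin{proof}
For $y\in B_r(z)$ we have $\phi(y)\approx r^{-n/2}$ and $r+|h|\le2(r+|x-z|)$. By Jensen's inequality, the left-hand side of \eqref{osc1} is at most
\[
C\iint\phi(x)\phi(y)\frac{|v(x)-v(y)|^2}{(r+|h|)^{n+2s}}\,dx\,dy .
\]
Since $n+2s\ge2$, we have $(r+|h|)^{-n-2s}\le CK(h)|h|^2/(t+|h|^2)$. Now \eqref{window} gives \eqref{osc1}.

Estimate \eqref{osc2} follows from \eqref{osc1}, because $\omega^N\phi\le C_Nr^{n/2+2s}(r+|x-z|)^{-n-2s}$.

For \eqref{osc3}, restrict the integral defining $\sigma_t(z)$ to $B_{2r}(z)\times B_{2r}(z)$. On this set the expression \eqref{window} is at least $cr^{-n}$, and $t^{-1}|h|^2K(h)\ge cr^{-n-2s}$.
\end{proof}

A correction of size $\beta_t$ makes the localized stress invertible.

\begin{lem}\label{invert}
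There are constants $C_1,C_2$ such that $T_t=T_t^0+C_1\beta_tI$ satisfies
\[
|T_t|\le C_2\mu_t,\qquad |t(\partial_t-\Delta)T_t|\le C_2\sigma_t,\qquad |T_t\theta|\ge\kappa\mu_t|\theta|\quad\text{for all }\theta\in\R^n.
\]
\end{lem}
\begin{proof}
The first two bounds hold for any fixed $C_1$. Indeed, $J$ is bounded, $t\partial_ta_t=\frac{|h|^2}{16t}a_t$, and $\big|t\partial_t\frac{|h|^2}{t+|h|^2}\big|\le\frac{|h|^2}t$.

For the third bound, let $|\theta|=1$ and take $w$ from \eqref{K}. Put $k=(w\cdot J\theta-\kappa)K$, and let $L_k$ be the operator with kernel $k$. The kernel $k$ is even, $|k|\le CK$, and the symbol of $L_k$ is nonnegative. With $V=v-\bar v$ and $f=\phi V\in H^s$, we have the identity
\[
|f(x)-f(y)|^2=\phi(x)\phi(y)|v(x)-v(y)|^2+\big(\phi(x)-\phi(y)\big)\big(\phi(x)|V(x)|^2-\phi(y)|V(y)|^2\big).
\]
Multiply it by $k(x-y)$ and integrate. The left-hand side gives a nonnegative number, by Plancherel's theorem. Hence
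\[
\iint\phi(x)\phi(y)|v(x)-v(y)|^2k(h)\,dx\,dy\ge-2\int\phi\,|L_k\phi|\,|V|^2\,dx .
\]
Since $2s<1$,
\[
|L_k\phi(x)|\le C\int|\phi(x)-\phi(y)|K(x-y)\,dy\le Cr^{n/2}(r+|x-z|)^{-n-2s}.
\]
By \eqref{window}, \eqref{osc1} and $w\cdot\theta\ge\kappa$, we obtain $w\cdot T^0_t\theta\ge\kappa\mu_t-C\beta_t$. The choice $C_1=C/\kappa$ gives $w\cdot T_t\theta\ge\kappa\mu_t$.
\end{proof}

Stationarity enters only through the next lemma. The divergence is taken row by row.

\begin{lem}\label{diverg}
For $z\in B_1$ and $0<t\le1$,
\[
t|\dv T_t(z)|^2\le C\mu_t(z)R_t(z),\qquad\text{where }R_t=t^s+\sum_{k\ge0}2^{-ks}\sigma_{4^kt}.
\]
\end{lem}
\begin{proof}
Fix $i$, let $\mathbf e_i$ be the $i$-th basis vector, and put $X=G_t(\cdot-z)\mathbf e_i=\phi^2\mathbf e_i$. Take $\psi$ as in the proof of Lemma \ref{stat}, and split $K=K_1+K_2$ with $K_1=\psi(\cdot/r)K$. We have
\[
(\dv T^0_t)_i(z)=-\int a_t(h)\,J(h):DX(\bar x)\,d\nu-\int F\dv X\,dx .
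\]
Therefore $(\dv T^0_t)_i(z)=-\dE(v,F)[X]+I_1+I_2$, where
\begin{align*}
I_1&=\int\Big(\frac{\cD_XK_1(x,y)}{K(h)}-a_t(h)\,J(h):DX(\bar x)\Big)d\nu,\\
I_2&=\frac12\iint|v(x)-v(y)|^2\dv_x\big(K_2(x-y)X(x)\big)\,dx\,dy .
\end{align*}

\noindent\textbf{Step 1. The first variation.}
Take $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_{3/2}$. The derivative of $(1-\chi)X$ is bounded uniformly in $z\in B_1$ and $t\le1$. So \eqref{trivial} and \eqref{vbound} give $|\dE(v,F)[(1-\chi)X]|\le C$.

Next, $\dE(u,F)[\chi X]=0$ and $u=v$ in $B_3$. Hence
\[
\dE(v,F)[\chi X]=\frac12\int_{|y|>3}\int_{B_2}\big(|v(x)-v(y)|^2-|v(x)-u(y)|^2\big)\dv_x\big(K(x-y)\chi X(x)\big)\,dx\,dy .
\]
The bracket equals $2(v(x)-\bar v)\cdot(u(y)-v(y))$ plus a function of $y$ alone. The latter contributes zero to the integral in $x$. The divergence is bounded by $Cr^{-1}\omega(x)\phi(x)^2|y|^{-n-2s}$. By \eqref{vbound} and \eqref{osc2},
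\[
|\dE(v,F)[\chi X]|\le Cr^{s-1}\beta_t^{1/2}.
\]
Since $\mu_t\ge1$, we conclude that $t|\dE(v,F)[X]|^2\le Ct^s\mu_t$.

\smallskip
\noindent\textbf{Step 2. Estimate of $I_1$ and $\nabla\beta_t$.}
Put $\hat G=\exp(|\bar x-z|/r)\,G_t(\bar x-z)$. If $|h|\le2r$, then $r|DX|+r^2|D^2X|\le C\hat G$ on the segment $[x,y]$. Taylor's formula gives
\[
\Big|\frac{\cD_XK(x,y)}{K(h)}-J(h):DX(\bar x)\Big|\le C|h|r^{-2}\hat G\qquad\text{for }|h|\le2r .
\]
The term of $\cD_XK_1/K$ in which the derivative falls on $\psi$ is supported in $r\le|h|\le2r$, and it obeys the same bound. For all $h$, we also have
\[
|\psi(h/r)-a_t(h)|\le C\frac{|h|}ra_t(h),\qquad \frac{|h|^2}{t+|h|^2}\le\frac{|h|}r,\qquad r|\nabla G_t(\bar x-z)|\le C\hat G .
\]
It follows that
\[
r|I_1|+r|\nabla\beta_t|\le C\int\frac{|h|}r\,a_t(h)\,\hat G\,d\nu .
\]
Now $\hat G^2\le CG_t(\bar x-z)G_{4t}(\bar x-z)$ and $a_t\le a_{4t}$. The Cauchy--Schwarz inequality gives
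\[
t|I_1|^2+t|\nabla\beta_t|^2\le C\mu_t\sigma_{4t}.
\]

\noindent\textbf{Step 3. Estimate of $I_2$.}
Let $V=v-\bar v$. Functions of $y$ alone again contribute zero. So in $I_2$ we may replace $|v(x)-v(y)|^2$ by $|V(x)|^2-2V(x)\cdot V(y)$. Furthermore,
\[
|\dv_x(K_2(x-y)X(x))|\le\frac{C\omega(x)\phi(x)^2}{r\,(r+|h|)^{n+2s}},\qquad \frac1{r+|h|}\le\frac{\omega(x)}{r+|y-z|}.
\]
Together with \eqref{osc2}, this yields
\[
r|I_2|\le C\beta_t+Cr^s\beta_t^{1/2}\int\frac{|V(y)|}{(r+|y-z|)^{n+2s}}\,dy .
\]
Decomposing into annuli and telescoping the averages, we bound the last integral by
\[
Cr^{-2s}\sum_{j\ge0}2^{-2js}\sum_{k=0}^j(2^kr)^sY_{2^kr}(z)^{1/2}\le Cr^{-s}\sum_{k\ge0}2^{-ks}Y_{2^kr}(z)^{1/2}.
\]
By \eqref{basic}, \eqref{osc3} and the Cauchy--Schwarz inequality, $t|I_2|^2\le C\mu_t\sum_{k\ge0}2^{-ks}\sigma_{4^kt}$.

Since $\dv T_t=\dv T^0_t+C_1\nabla\beta_t$, the three steps prove the lemma.
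\end{proof}

\section{$L^q$-estimate of the energy density}
We keep the normalization \eqref{normal}. By \eqref{vbound},
\begin{equation}\label{size}
\mu_t\le Ct^{-n/2}\ \text{ and }\ \int_{B_1}\mu_t\,dz\le C\quad(t\le1),\qquad\quad \mu_t\le C\ \text{ and }\ \sigma_t\le Ct^{-n/2}\quad(t\ge1).
\end{equation}

\begin{lem}\label{bellman}
There is $q=q(n,s,K)\in(1,2)$ such that
\[
\int_{B_{1/2}}F^q\,dz+\int_0^1\int_{B_{1/2}}\mu_t^{q-1}\sigma_t\,dz\,\frac{dt}t\le C .
\]
\end{lem}
\begin{proof}
We work in $B_1\times(0,1]$. Put $S=T/\mu$ and $\mathcal H=t(\partial_t-\Delta)$.

\smallskip
\noindent\textbf{Step 1. A differential inequality.}
We have $\dv T=S\nabla\mu+\mu\dv S$. By Lemma \ref{invert}, $|S\nabla\mu|\ge\kappa|\nabla\mu|$. Lemma \ref{diverg} therefore gives
\begin{equation}\label{grad}
t\,\frac{|\nabla\mu|^2}{\mu}\le C\big(t\mu|\nabla S|^2+R\big).
\end{equation}
Let $M=1+2C_2^2$, and define
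\[
U=M\mu-\frac{|T|^2}\mu=\mu\,(M-|S|^2).
\]
Then $\mu\le U\le M\mu$. The second derivative of the function $(T,\mu)\mapsto|T|^2/\mu$ in the direction $(\dot T,\dot\mu)$ is $2|\dot T-S\dot\mu|^2/\mu$. Hence, by \eqref{basic} and Lemma \ref{invert},
\[
\mathcal HU=(M+|S|^2)\sigma-2S:\mathcal HT+2t\mu|\nabla S|^2\ge\sigma+2t\mu|\nabla S|^2 .
\]
Since $|\nabla U|\le C(|\nabla\mu|+\mu|\nabla S|)$, estimate \eqref{grad} gives $t|\nabla U|^2/U\le C_3(t\mu|\nabla S|^2+R)$.

Suppose that $0<q-1\le\min\{2/C_3,\,s/(2n)\}$. Then
\begin{equation}\label{super}
\mathcal H(U^q)=qU^{q-1}\Big(\mathcal HU-(q-1)\frac{t|\nabla U|^2}U\Big)\ge\mu^{q-1}\sigma-C(q-1)\mu^{q-1}R .
\end{equation}
Here and in Step 2, the constants do not depend on $q$.

\smallskip
\noindent\textbf{Step 2. Integration and absorption.}
Take $\zeta\in C_c^\infty(B_1)$ with $\zeta\ge0$ and $\zeta=1$ on $B_{1/2}$. For $t_0\in(0,1)$, put
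\[
\mathcal I=\int_{t_0}^1\int\zeta\mu_t^{q-1}\sigma_t\,dz\,\frac{dt}t<\infty .
\]
We integrate \eqref{super} against $\zeta\,dz\,dt/t$ and obtain
\[
\int\zeta U_{t_0}^q\,dz+\mathcal I\le\int\zeta U_1^q\,dz+\int_{t_0}^1\int|\Delta\zeta|U_t^q\,dz\,dt+C(q-1)\int_{t_0}^1\int\zeta\mu_t^{q-1}R_t\,dz\,\frac{dt}t .
\]
By \eqref{size}, $\mu_t^{q-1}\le Ct^{-s/4}$ for $t\le1$. So the first two terms on the right are bounded, and so is the contribution of the term $t^s$ in $R_t$.

For the rest of $R_t$, the last inequality in \eqref{basic} gives $\mu_t^{q-1}\le2^{ks/2}\mu_{4^kt}^{q-1}$. Thus
\[
\sum_{k\ge0}2^{-ks}\int_{t_0}^1\int\zeta\mu_t^{q-1}\sigma_{4^kt}\,dz\,\frac{dt}t\le\sum_{k\ge0}2^{-ks/2}\int_{t_0}^\infty\int\zeta\mu_t^{q-1}\sigma_t\,dz\,\frac{dt}t\le C(\mathcal I+1),
\]
where we used \eqref{size} for $t\ge1$.

We now fix $q$ so close to $1$ that the term containing $\mathcal I$ can be absorbed. Then $\int\zeta\mu_{t_0}^q\,dz+\mathcal I\le C$. Since $\mu_{t_0}\ge G_{t_0}*F\to F$ a.e.\ as $t_0\to0$, Fatou's lemma completes the proof.
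\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Stationarity is preserved by the transformations
\[
(u,F)\mapsto\big(\lambda u(x_0+\rho\,\cdot)+b,\ \lambda^2\rho^{2s}F(x_0+\rho\,\cdot)\big).
\]
By a covering argument, it suffices to prove $\int_{B_{1/4}}e^q\,dx\le C$ under \eqref{normal}. In view of \eqref{vbound} and Lemma \ref{bellman}, only $\Gamma(v)$ remains to be estimated. Put
\[
A_r(x)=\int_0^rY_\rho(x)\,\frac{d\rho}\rho .
\]
At a Lebesgue point $x$ of $v$, telescoping gives
\[
\rho^{-s}\Big(\fint_{B_\rho(x)}|v(y)-v(x)|^2\,dy\Big)^{1/2}\le C\sum_{k\ge0}2^{-ks}Y_{2^{-k}\rho}(x)^{1/2}.
\]
The square of the $L^2(d\rho/\rho)$ norm of the left-hand side is comparable to $\Gamma(v)(x)$. By Minkowski's inequality and the bound $Y_\rho\le C\rho^{-n-2s}$,
\begin{equation}\label{pointwise}
\Gamma(v)\le CA_\infty\le CA_{1/4}+C\quad\text{a.e.}
\end{equation}
Next, for $\rho\le r$, Fubini's theorem gives
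\[
\int_{B_r(z)}Y_\rho\,dx\le C\rho^{-n-2s}\iint_{(B_{2r}(z)\times B_{2r}(z))\cap\{|h|\le2\rho\}}|v(x)-v(y)|^2\,dx\,dy .
\]
Integrating in $d\rho/\rho$ and using \eqref{window}, we find
\begin{equation}\label{average}
\fint_{B_r(z)}A_r\,dx\le C\mu_{r^2}(z).
\end{equation}
We now apply, in this order, \eqref{osc3}, Fubini's theorem, Jensen's inequality (as $q-1<1$) and \eqref{average}:
\begin{align*}
\int_{B_{1/4}}A_{1/4}^q\,dx&=q\int_0^{1/4}\int_{B_{1/4}}A_r^{q-1}Y_r\,dx\,\frac{dr}r\\
&\le C\int_0^{1/4}\int_{B_{1/4}}A_r(x)^{q-1}\fint_{B_r(x)}\sigma_{r^2}(z)\,dz\,dx\,\frac{dr}r\\
&\le C\int_0^{1/4}\int_{B_{1/2}}\sigma_{r^2}(z)\Big(\fint_{B_r(z)}A_r\,dx\Big)^{q-1}dz\,\frac{dr}r\\
&\le C\int_0^1\int_{B_{1/2}}\sigma_t\,\mu_t^{q-1}\,dz\,\frac{dt}t .
\end{align*}
Lemma \ref{bellman} and \eqref{pointwise} complete the proof.
\end{proof}

\section{Comparison estimates}
Let $\pi$ be the nearest point projection onto $\cN$, defined in a tubular neighbourhood. Let $\Pi$ be a bounded Lipschitz matrix-valued function on $\R^d$ such that, near $\cN$, $\Pi(b)$ is the orthogonal projection onto $T_{\pi(b)}\cN$. Write $\mathsf d(b)=\dist(b,\cN)$.

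At points of $\cN$, the symmetric matrix $D^2W$ vanishes on the tangent space and is positive definite on the normal space. By Taylor's formula, for $|b|\le\Lambda$,
\begin{equation}\label{W}
W\approx\mathsf d^2,\qquad|\nabla W|\le C\mathsf d,\qquad |\Pi\nabla W|=o(\mathsf d)\ \text{ as }\mathsf d\to0 .
\end{equation}
Moreover, $\nabla W\cdot\nabla\mathsf d\ge c\,\mathsf d$ when $\mathsf d>0$ is small. We also note that for $b\in\cN$ and $b'\in\R^d$,
\begin{equation}\label{curv}
|(I-\Pi(b))(b-b')|\le C|b-b'|^2+\mathsf d(b').
\end{equation}
This is clear for $b'\in\cN$, and it follows in general by replacing $b'$ with a nearest point of $\cN$.

If $u\in\cS_\eps$, then $u(x_0+\rho\,\cdot)\in\cS_{\eps/\rho}$, and $\Theta$ is invariant under this scaling. By Lemma \ref{stat}, Theorem \ref{main} applies to every element of $\cS_\eps$.

\begin{lem}\label{rhs}
Let $0\le\eps\le4$, $u\in\cS_\eps(B_4)$ and $\eta=\int_{B_4}e\,dx<\infty$. There is $g\ge0$ with $\|g\|_{L^q(B_1)}\le C\eta$ such that $Lu$ is a function in $B_1$ and
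\[
|Lu|\le g+C\eta^{1/2}\quad\text{in }B_1.
\]
If $\eps>0$, then we also have, in $B_1$,
\[
\eps^{-2s}\mathsf d(u)\le g+C\eta^{1/2},\qquad F\le C\eps^{2s}\eta+C\eps^{2s(q-1)}g^q .
\]
\end{lem}
\begin{proof}
Theorem \ref{main} gives $\|e\|_{L^q(B_3)}\le C\eta$. By \eqref{W} and the definition of $\cS_0$, we have $\int_{B_4}\mathsf d(u)^2\,dx\le C\eta$. Since $\mathsf d$ is $1$-Lipschitz, \eqref{poinc} gives
\begin{equation}\label{tail}
\int\frac{\mathsf d(u(y))}{(1+|y|)^{n+2s}}\,dy\le C\eta^{1/2}.
\end{equation}

\noindent\textbf{The case $\eps=0$.}
Let $\varphi\in C_c^\infty(B_1;\R^d)$. Then $\Pi(u)\varphi$ is an admissible tangent field, so
\[
\langle Lu,\varphi\rangle=\langle Lu,(I-\Pi(u))\varphi\rangle=\iint\varphi(x)\cdot\big(I-\Pi(u(x))\big)(u(x)-u(y))K(x-y)\,dx\,dy .
\]
The last integral converges absolutely by \eqref{curv}, since $\mathsf d(u)=0$ in $B_4$. By \eqref{curv} and \eqref{tail}, $|Lu|\le C\Gamma(u)+C\eta^{1/2}$ in $B_1$. We take $g=Ce$.

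\smallskip
\noindent\textbf{The case $\eps>0$.}
Let $\chi$ be a smooth cutoff supported in the tubular neighbourhood and equal to $1$ near $\cN$. Put
\[
\Psi(b)=\big(\chi(b)(b-\pi(b)),\ 1-\chi(b)\big)\in\R^{d+1},\qquad\varrho=|\Psi(u)| .
\]
The map $\Psi$ has bounded first and second derivatives. We have $|\Psi|=\mathsf d$ near $\cN$, and $|\Psi|\approx\mathsf d$ on $\{|b|\le\Lambda\}$. For $b\notin\cN$ and any $b'$,
\[
|\Psi(b')|\ge\frac{\Psi(b)}{|\Psi(b)|}\cdot\Psi(b')\ge|\Psi(b)|+\nabla|\Psi|(b)\cdot(b'-b)-C|b'-b|^2 .
\]
By Lemma \ref{stat}, $u$ is $C^1$ and \eqref{eq} holds pointwise. So at the points of $B_4$ where $\varrho>0$,
\[
L\varrho\le-\eps^{-2s}\,\nabla|\Psi|(u)\cdot\nabla W(u)+C\Gamma(u).
\]
Where $u$ is near $\cN$, the first term on the right is at most $-c\eps^{-2s}\varrho$. Where $u$ is away from $\cN$, we have $\eps^{-2s}\le CF$. Where $\varrho=0$, we have $L\varrho\le0$. Hence, with $\lambda=c\eps^{-2s}$,
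\[
L\varrho+\lambda\varrho\le Ce\quad\text{in }B_4 .
\]

Take $\zeta\in C_c^\infty(B_3)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_2$. By \eqref{product},
\[
(L+\lambda)(\zeta\varrho)\le C\zeta e+f,\qquad f(x)=\int(\zeta(x)-\zeta(y))\varrho(y)K(x-y)\,dy .
\]
We have $\int|\zeta(x)-\zeta(y)|K(x-y)\,dx\le C(1+|y|)^{-n-2s}$. So \eqref{tail} gives
\[
\|f\|_{L^1(\R^n)}+\|f\|_{L^\infty(B_{3/2})}\le C\eta^{1/2}.
\]
Since $\zeta\varrho$ is Lipschitz with compact support, $\zeta\varrho=\mathcal G_\lambda*(L+\lambda)(\zeta\varrho)$. By (L3) and $\lambda\ge c$,
\[
\lambda\varrho\le g_0+C_4\eta^{1/2}\ \text{ in }B_1,\qquad g_0:=C\lambda\,\mathcal G_\lambda*(\zeta e),\qquad\|g_0\|_{L^q}\le C\eta .
\]
As $|Lu|+\eps^{-2s}\mathsf d(u)\le C\lambda\varrho$, the first two claims follow with $g=Cg_0$.

Finally, $F\le C\lambda\varrho^2$. Where $\lambda\varrho\le2C_4\eta^{1/2}$, this gives $F\le C\eta/\lambda$. Elsewhere $\lambda\varrho\le2g_0$. Since $\varrho\le C$ and $q<2$, there we have $F\le C\lambda\varrho^q\le C\lambda^{1-q}g_0^q$.
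\end{proof}

\begin{lem}\label{decay}
There are $\eta_1>0$ and $\vartheta\in(0,\frac1{16}]$ with the following property. If $u\in\cS_\eps(B_\rho(x))$, $0\le\eps\le\rho$ and $\Theta(x,\rho)\le\eta_1$, then
\[
\Theta(x,\vartheta\rho)\le\vartheta^s\,\Theta(x,\rho).
\]
\end{lem}
\begin{proof}
By scaling we may assume that $B_\rho(x)=B_4$ and $\eta=\int_{B_4}e\,dx\le1$. By Lemma \ref{rhs}, $Lu=f_1+f_2$ in $B_1$, with
\[
\|f_1\|_{L^q(B_1)}\le C\eta,\qquad\|f_2\|_{L^\infty(B_1)}\le C\eta^{1/2}.
\]
Let $\tilde u$ solve $L\tilde u=f_2$ in $B_1$, with $\tilde u=u$ outside $B_1$. The maximum principle gives $|\tilde u|\le C$. Thus $w=u-\tilde u\in H^s(\R^n)$ is bounded, vanishes outside $B_1$, and solves $Lw=f_1$ in $B_1$.

We test this equation with $w$. Using $|w|\le C$, $q'>2$ and the Poincar\'e inequality, we obtain
\[
\frac12\int_{\R^n}\Gamma(w)\,dx=\int f_1\cdot w\,dx\le C\eta\|w\|_{L^{q'}}\le C\eta\|w\|_{L^2}^{2/q'}\le C\eta\Big(\int_{\R^n}\Gamma(w)\,dx\Big)^{1/q'} .
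\]
Hence $\|w\|_{L^2}^2+\int\Gamma(w)\,dx\le C\eta^q$. Together with \eqref{poinc}, this gives $\|\tilde u-(u)_{B_4}\|_*^2\le C\eta$. Lemma \ref{linear} then yields $\Gamma(\tilde u)\le C\eta$ in $B_{1/4}$.

Now use $\Gamma(u)\le2\Gamma(\tilde u)+2\Gamma(w)$ and the bound for $F$ in Lemma \ref{rhs}. For $\vartheta\le\frac1{16}$ we get $\int_{B_{4\vartheta}}e\,dx\le C(\vartheta^n\eta+\eta^q)$, that is,
\[
\Theta(0,4\vartheta)\le C\big(\vartheta^{2s}+\vartheta^{2s-n}\eta^{q-1}\big)\Theta(0,4).
\]
It remains to choose first $\vartheta$ and then $\eta_1$ small.
\end{proof}

\section{Regularity and compactness}
\begin{proof}[Proof of Theorem \ref{reg}]
We may take $B_r(x_0)=B_1$. Put $\eta_0=2^{-n}\eta_1$ and $\gamma=s^2/(2n)$, and let $x\in B_{1/2}$. Then $\Theta(x,\frac12)\le\eta_1$. We iterate Lemma \ref{decay} as long as the radius is at least $\eps$. This gives
\[
\Theta(x,\rho)\le C\rho^s\qquad\text{for }\eps/2\le\rho\le1/2,\ \rho>0 .
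\]
For $0<\rho<\eps/2$, this bound at the radius $\eps/2$ and Lemma \ref{stat} give
\[
\Theta(x,\rho)\le C\min\big\{(\rho/\eps)^{2s},\ (\eps/\rho)^{n-2s}\eps^s\big\}\le C(\rho/\eps)^s\eps^{s^2/n}.
\]
In the last step we took the geometric mean with weights $1-\frac sn$ and $\frac sn$. In all cases,
\begin{equation}\label{morrey}
\fint_{B_\rho(x)}|u-(u)_{B_\rho(x)}|^2\,dy\le C\Theta(x,\rho)\le C\rho^{2\gamma}\qquad\text{for }x\in B_{1/2},\ 0<\rho\le\tfrac12 .
\end{equation}
Campanato's theorem gives the H\"older estimate.

If $\eps>0$, then \eqref{morrey} also gives $|u(x)-(u)_{B_{\eps/2}(x)}|\le C\eps^\gamma$. By \eqref{W},
\[
\fint_{B_{\eps/2}(x)}\mathsf d(u)^2\,dy\le C\Theta(x,\eps/2)\le C\eps^{2\gamma}.
\]
Hence $\mathsf d(u(x))\le C\eps^\gamma$.

Now let $u\in\cS_0(\Omega)$. Suppose that $B_r(x)\subset\Omega$ and $\Theta(x,r)\le\eta_0$. By \eqref{morrey}, $B_{r/2}(x)$ does not meet $\Sigma(u)$, and $u$ is H\"older continuous there. So $\Sigma(u)$ is relatively closed, and $u\in C^\gamma_\loc(\Omega\setminus\Sigma(u))$.

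It also follows that $\Theta(x,r)>\eta_0$ whenever $x\in\Sigma(u)$ and $B_r(x)\subset\Omega$. For such balls, H\"older's inequality gives $\int_{B_r(x)}e^q\,dy\ge cr^{n-2sq}$. Since $e\in L^q_\loc(\Omega)$, a family of disjoint balls of small radius $r$, centred on a given compact subset of $\Sigma(u)$, has $O(r^{2sq-n})$ members. This is the dimension bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
The sequence is bounded in $L^\infty(\R^n)$ and in $H^s_\loc(\Omega)$. So a subsequence converges a.e.\ in $\R^n$ to some $u$. By Lemma \ref{rhs} and scaling, $Lu_k$ is bounded in $L^q_\loc(\Omega)$, and the estimate for $F_k$ in (ii) holds. In particular, $u\in\cN$ a.e.\ in $\Omega$.

\smallskip
\noindent\textbf{Step 1. Gain of differentiability.}
Let $\zeta\in C_c^\infty(\Omega)$ and $v_k=\zeta u_k$. The last term in \eqref{product} is bounded by $C_\zeta\Lambda(1+|x|)^{-n-2s}$. Hence $Lv_k$ is bounded in $L^q(\R^n)$. Put $w=v_k(\cdot+h)-v_k$. With constants independent of $k$ and $h$,
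\[
\int m(\xi)\,|\exp(i\xi\cdot h)-1|^2|\hat v_k(\xi)|^2\,d\xi=C\int Lw\cdot w\,dx\le C\|w\|_{L^{q'}}\le C\|w\|_{L^2}^{2/q'}\le C|h|^{2s/q'} .
\]
Let $0<\tau<s/q'$. We multiply by $|h|^{-n-2\tau}$ and integrate over $|h|<1$. This shows that $v_k$ is bounded in $H^{s+\tau}(\R^n)$. Since $s+s/q'=s(2-\frac1q)$, compact embedding gives (i).

\smallskip
\noindent\textbf{Step 2. Convergence of the energy.}
Let $\Omega'\Subset\Omega$, and choose $\zeta=1$ near $\overline{\Omega'}$. Then
\[
\Gamma(u_k-u)\le2\Gamma(\zeta(u_k-u))+2\Gamma((1-\zeta)(u_k-u)).
\]
Both terms tend to zero in $L^1(\Omega')$: the first by (i), and the second by dominated convergence. Therefore $|u_k(x)-u_k(y)|^2K(x-y)$ converges in $L^1(\Omega'\times\R^n)$ to the corresponding expression for $u$. This proves (ii). It also gives $\dE(u,0)[X]=\lim_k\dE(u_k,F_k)[X]=0$.

\smallskip
\noindent\textbf{Step 3. The limit is harmonic.}
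If $\eps_k=0$, then $\Pi(u_k)Lu_k=0$ in $\Omega$. If $\eps_k>0$, then \eqref{W} gives
\[
|\Pi(u_k)Lu_k|\le\epsilon_k(x)\,\eps_k^{-2s}\mathsf d(u_k),
\]
where the functions $\epsilon_k$ are uniformly bounded and tend to zero a.e.\ in $\Omega$. By Lemma \ref{rhs}, $\eps_k^{-2s}\mathsf d(u_k)$ is bounded in $L^q_\loc$. In either case, $\Pi(u_k)Lu_k\to0$ in $L^1_\loc(\Omega)$.

On the other hand, $Lu_k\rightharpoonup Lu$ in $L^q_\loc(\Omega)$ and $\Pi(u_k)\to\Pi(u)$ in $L^{q'}_\loc(\Omega)$. Hence $\Pi(u)Lu=0$ a.e.\ in $\Omega$. By mollification, $\langle Lu,\varphi\rangle=\int Lu\cdot\varphi\,dx$ for bounded $\varphi\in H^s$ with compact support in $\Omega$. Thus $u\in\cS_0(\Omega)$.

\smallskip
\noindent\textbf{Step 4. Uniform convergence.}
Let $x\in\Omega\setminus\Sigma(u)$. Choose $B_r(x)\Subset\Omega$ on which the scaled energy of $u$ is less than $\eta_0$. By (ii), the same holds for $u_k$ when $k$ is large. By Theorem \ref{reg}, $u_k$ is bounded in $C^\gamma(B_{r/2}(x))$. This gives (iii).
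\end{proof}

\begin{proof}[Proof of Corollary \ref{phase}]
Off $\Sigma(u)$, the map $u$ is continuous with values in a finite set, so it is locally constant. Conversely, if $u$ is a.e.\ constant near $x$, then $\Gamma(u)$ is bounded near $x$, and so $x\notin\Sigma(u)$.

Let $\delta$ be less than half the smallest distance between distinct points of $\cN$. By (iii), every compact subset of $\Omega\setminus\Sigma(u)$ misses $Z_k$ for large $k$.

Suppose that a ball $B\subset\Omega$ centred on $\Sigma(u)$ misses $Z_k$ for infinitely many $k$. Each such $u_k$ is continuous, so on $B$ it stays within $\delta$ of a single point of $\cN$. Then $u$ is a.e.\ constant in $B$, which is a contradiction. These two statements give the local Hausdorff convergence.
\end{proof}

\appendix
\section{Admissible kernels}
We use the following theorem of Berck \cite{Ber}. \emph{If $\mathcal B\subset\R^n$ is an origin-symmetric convex body, $p>-1$ and $p\ne0$, then $\xi\mapsto\big(\int_{\mathcal B}|\xi\cdot x|^p\,dx\big)^{1/p}$ is a norm.}

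In polar coordinates, every even function $k$ that is homogeneous of degree $-n-2s$ and bounded on the sphere satisfies
\begin{equation}\label{polar}
\int(1-\cos(\xi\cdot h))k(h)\,dh=c_s\int_{\mathbb S^{n-1}}|\xi\cdot\omega|^{2s}k(\omega)\,d\omega,\qquad c_s>0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{kernels}]
(a) By \eqref{polar}, $m(\xi)$ is a constant multiple of $\int_{\|x\|\le1}|\xi\cdot x|^{2s}\,dx$. By Berck's theorem, $N=m^{1/(2s)}$ is a norm. Given a unit vector $\theta$, the Hahn--Banach theorem provides $w$ with
\[
w\cdot\theta=N(\theta),\qquad|w\cdot\xi|\le N(\xi)\quad\text{for all }\xi .
\]
For small $\tau>0$, let $A_\tau=I+\tau\,w\otimes\theta$. A change of variables gives
\begin{equation}\label{linearchange}
\int(1-\cos(\xi\cdot h))\,K(A_\tau h)(\det A_\tau)^2\,dh=\det A_\tau\;N(A_\tau^{-T}\xi)^{2s}.
\end{equation}
By dominated convergence, the derivative of the left-hand side at $\tau=0$ is
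\[
\int(1-\cos(\xi\cdot h))\,(w\cdot J(h)\theta)\,K(h)\,dh .
\]
On the right-hand side, $\det A_\tau=1+\tau N(\theta)$ and $A_\tau^{-T}\xi=\xi-\tau(w\cdot\xi)\theta+O(\tau^2)$. The triangle inequality gives
\[
N(A_\tau^{-T}\xi)\ge(1-\tau N(\theta))N(\xi)-O(\tau^2).
\]
So the derivative of \eqref{linearchange} at $\tau=0$ is at least $(1-2s)N(\theta)\,m(\xi)$. Since $N(\theta)\ge c$ and $|w|\le C$ uniformly in $\theta$, condition \eqref{K} follows after normalizing $w$.

(b) On the sphere,
\[
J(\omega)K(\omega)=2aI+\big(\nabla_{\mathbb S}a-(n+2s)a\,\omega\big)\otimes\omega .
\]
Integration by parts on the sphere gives $\int\nabla_{\mathbb S}a\otimes\omega\,d\omega=\int a\,(n\,\omega\otimes\omega-I)\,d\omega$. As $s\to0$, we have $|\xi\cdot\omega|^{2s}\to1$ in $L^1(\mathbb S^{n-1})$, uniformly for $|\xi|=1$. Therefore
\[
\int_{\mathbb S^{n-1}}|\xi\cdot\omega|^{2s}\big(J(\omega)-\tfrac12I\big)K(\omega)\,d\omega\longrightarrow\frac12\Big(\int_{\mathbb S^{n-1}}a\,d\omega\Big)I
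\]
uniformly for $|\xi|=1$. By \eqref{polar}, condition \eqref{K} holds for small $s$ with $w=\theta$ and $\kappa=\frac12$.
\end{proof}

\end{document}
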